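\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\bP}{\mathbb P}\newcommand{\bC}{\mathbb C}\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}\newcommand{\bG}{\mathbb G}
\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}\newcommand{\cX}{\mathcal X}
\newcommand{\cH}{\mathcal H}\newcommand{\fb}{\mathfrak b}
\newcommand{\MK}{\mathcal M^{\mathrm K}}\newcommand{\fMK}{\mathfrak M^{\mathrm K}}
\newcommand{\I}{\mathrm I}\newcommand{\II}{\mathrm{II}}
\newcommand{\III}{\mathrm{III}}\newcommand{\IV}{\mathrm{IV}}
\newcommand{\hW}{\widehat W}\newcommand{\sst}{\mathrm{ss}}
\newcommand{\git}{\mathbin{/\mkern-6mu/}}
\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Pf}{Pf}\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\dv}{div}
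\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}

\title[K-moduli of $V_{22}$ as a GIT quotient]{The K-moduli space of prime Fano threefolds of genus twelve as a GIT quotient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify the whole K-moduli space of prime Fano threefolds of genus twelve with a GIT quotient of an explicit blowup of the space of nets of quadrics in $\bP^3$, and we list the unstable configurations. Away from two of the four boundary divisors we also determine the K-moduli stack: its members are nodal varieties of twisted cubics, and their K-semistability is read off from the net. As applications, we compute the rational class group, contract one boundary divisor to a surface, and find a K-unstable one-nodal $V_{22}$.
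\end{abstract}

\maketitle

\section{Introduction}

K-stability provides projective moduli spaces of Fano varieties; see \cite{Xu25}. The general theory does not say what these spaces look like. Most complete answers, such as the one for cubic threefolds \cite{LX19}, come from matching the K-moduli space with a GIT quotient.

Let $\MK$ be the reduced K-moduli stack of prime Fano threefolds of genus twelve, or $V_{22}$, and let $\fMK$ be its good moduli space. Kaloghiros, Liu, Petracci and Zhao \cite[Theorem 1.1]{KLPZ26} proved that the singular members form four divisors $\Delta_\I,\dots,\Delta_\IV$, whose general points are Prokhorov's one-nodal threefolds, and that members with isolated singularities are nodal. This describes the boundary at its generic points. They note that no explicit GIT compactification is known, and they predict that the class group of $\fMK$ has rank three.

In this paper we describe $\fMK$ in every codimension.

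\subsection{K-moduli of $V_{22}$ and nets of quadrics}

Put $N=\bC^3$, $V=\bC^4$ and $G=\PGL(N)$. A \emph{net} is a linear map $q\colon N\to S^2V^*$. Its discriminant is the plane quartic $\Gamma=\det q$. Following Mukai, let $X_q$ be the scheme of determinantal nets of quadrics (generically, twisted cubics) apolar to $q$. For general $q$ it is a smooth $V_{22}$. Set
\[
T=\bP(N^*\otimes S^2V^*)\git\SL(V).
\]
There are two classical invariants: the Toeplitz invariant $\Lambda$ of degree $6$, and Salmon's invariant $I_{30}$, which vanishes when some member of the net has rank at most $2$.

We need one more covariant. Suppose that $q(x)=x_0\,\mathrm{Id}+x_1A+x_2B$. Put $\kappa=BA-AB$, and let $\kappa^*$ be its Pfaffian adjugate, so that $\kappa\kappa^*=\Pf\kappa=\Lambda$. Define
\begin{equation}\label{eq:Theta}
M(x)=q(x)\,\kappa^*\,q(x)\in\textstyle\bigwedge^2V,\qquad \Theta(x,y)=M(x)\wedge M(y).
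\end{equation}
Then $\Theta$ is a covariant of degree $10$ with values in $S^2(S^2N^*)$, that is, in symmetric $6\times6$ matrices.

Let $\pi\colon W\to T$ be the normalized graph of $\Theta\colon T\dashrightarrow\bP^{20}$. Let $h$ and $\theta$ be the hyperplane classes pulled back by $\Gamma$ and $\Theta$. Let $Z\subset W$ be the closure of the general block diagonal nets with two $2\times2$ blocks. Finally, let $\hW\to W$ be the normalized blowup of $Z$, with exceptional divisor $E$.

\begin{thm}\label{thm:main}
For $0<\epsilon\ll1$, the birational map $X_q\mapsto q$ extends to an isomorphism
\[
\fMK\ \simeq\ \hW\git_{16h+29\theta-\epsilon E}\,G .
\]
The divisor $\Delta_\I$ is the image of $E$. The divisor $\Delta_\II$ is the image of the only $\pi$-exceptional divisor that meets the semistable locus. The divisors $\Delta_\III$ and $\Delta_\IV$ are the strict transforms of $\{I_{30}=0\}$ and $\{\Lambda=0\}$. The CM line bundle is the descent of $16h+29\theta-5E$.
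\end{thm}

Stability can be made explicit. At a point of $W$ one has
\[
\Theta(x,y)=\sigma\,\Gamma(x,x,y,y)+C(x\wedge y),
\]
where $\sigma$ is a scalar and $C\in S^2N$ is a quadratic form on the lines of $\bP(N)$. Put $J=\langle\Gamma,C^2\rangle$.

\begin{thm}\label{thm:list}
A point of $W$ is unstable for $16h+29\theta$ if and only if one of the following holds.
\begin{enumerate}
\item $\sigma=\det C=J=0$.
\item $\Gamma$ has a quadruple point.
\item $\Gamma$ has a triple point $p$, and $C$ vanishes on all lines through $p$.
\item $\Gamma$ contains a double line $L$, and $C(L)=0$.
\item There is a flag $p\in L$ with $C(L,L')=0$ for all lines $L'\ni p$, and either $p$ is a triple point whose tangent cone contains $2L$, or $\Gamma$ is the sum of $L$ and a cubic meeting $L$ at $p$ to order at least $3$.
\end{enumerate}
A point of $\hW\setminus E$ is semistable if and only if it lies in $W^{\sst}$ and its orbit closure in $W^{\sst}$ misses $Z$.
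\end{thm}

\begin{cor}\label{cor:geometry}
The group $\mathrm{Cl}(\fMK)_\bQ$ has rank three. It is generated by the boundary divisors, subject to the relation $2\Delta_\I+\Delta_\III=\Delta_\II+5\Delta_\IV$. The divisors $\Delta_\I$ and $\Delta_\IV$ are disjoint. There is a birational morphism $\fMK\to W\git G$ which contracts $\Delta_\I$ onto the moduli surface of pairs of conics and is an isomorphism elsewhere.
\end{cor}

\subsection{The K-semistable threefolds}

A net with $\Gamma\ne0$ is \emph{simple} if $A$ and $B$ have no common invariant subspace other than $0$ and $V$. It is \emph{regular} if it is simple and has no member of rank at most $1$. A member of rank $2$ is \emph{tangential} if its singular line lies on another member.

\begin{thm}\label{thm:threefolds}
Let $q$ be a regular net. Then $X_q$ is a Gorenstein canonical $V_{22}$. It is K-semistable if and only if $I_{30}(q)\neq0$ or the following three conditions hold:
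\begin{enumerate}
\item[(a)] $\Gamma$ has only singularities of type $A_1$, $A_2$ and $A_3$;
\item[(b)] no member of the net is tangential;
\item[(c)] $\Lambda(q)\ne0$ or $J(q)\ne0$.
\end{enumerate}
Over $\fMK\setminus(\Delta_\I\cup\Delta_\II)$, the family $X_q$ gives an isomorphism of stacks $[\hW^{\sst}/G]\simeq\MK$. In particular, every K-semistable $V_{22}$ lying over this open set is some $X_q$ and has at worst nodes.
\end{thm}

Over $\Delta_\I\cup\Delta_\II$ we determine the moduli space only. We do not identify the stack there, nor give equations for the threefolds.

\subsection{Outline of the proof}

In Section \ref{sec:boundary} we compare the two sides in codimension one. The curve of lines identifies $\Delta_\I$ and $\Delta_\II$ with blowups of the two loci of decomposable nets. Three nodal threefolds with a $\bG_m$-action then determine the CM class.

The main work is in Section \ref{sec:GIT}. We prove that the semistable locus of $\hW$ has no further exceptional divisors, and that the CM class is ample on the quotient. The two projective varieties then have the same section ring. Section \ref{sec:proofs} contains the stability analysis.

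\subsection{History and prior work}

The model $X_q$ is due to Mukai \cite{Muk92} and was developed by Schreyer \cite{Sch01}. One-nodal $V_{22}$ were classified in \cite{Pro16}, and the general ones are K-polystable by \cite{DK25}. For the invariant theory of nets and their covariants, see \cite{Wal78,Giz07,Ott07,OS11}.

On $\{\Lambda=0\}$, the pair $(\Gamma,C)$ is a L\"uroth quartic with its Poncelet conic. Our Lemma \ref{lem:poncelet} is an elementary substitute for part of the sheaf-theoretic analysis of Barth \cite{Bar77} and Le Potier--Tikhomirov \cite{LPT01}. The second blowup follows the idea of Kirwan \cite{Kir85}. Lemma \ref{lem:CM} is a form of the known principle that K-semistable fillings minimize the CM degree; see \cite{BX19,Hat22}.

\subsection{Conventions and notations}

\begin{itemize}
\item We work over $\bC$. The CM class of a family $f$ of Fano threefolds is $\lambda=-f_*(-K_f)^4$.
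\item Given weights of sum zero on the coordinates of $N$, we write $\mu(\cdot)$ for the largest weight occurring in a tensor. Semistability means that the corresponding combination of $\mu$'s is always nonnegative.
\item For conics $Q_1,Q_2$, the symbol $Q_1\cdot Q_2$ denotes their symmetric product in $S^2(S^2N^*)$.
\item We use the standard facts on variation of GIT and on relative GIT \cite{Rei89,Tha96}.
\end{itemize}

\section{Preliminaries}

\subsection{Geometry and K-moduli of $V_{22}$}

Let $\cM$ be the stack of Fano threefolds of volume $22$ and Picard rank one with at worst nodes. It is smooth, nodes can be smoothed independently, and the smoothings are $V_{22}$ \cite{Nam97,JR11}. Its boundary consists of four divisors, again denoted by $\Delta_\I,\dots,\Delta_\IV$.

\begin{thm}[{\cite[Theorem 1.1 and Section 4.1]{KLPZ26}}]\label{thm:KLPZ}
The stack $\MK$ is smooth, and each of its singular members is a degeneration of one-nodal $V_{22}$. In particular $\MK\setminus\cM$ has codimension at least two.
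\end{thm}

We recall the one-nodal threefolds $X$ from \cite{Pro16,KP25}. They have small resolutions $Y$ and $Y^+$, with extremal contractions $f$ and $f^+$. Let $H$ and $H^+$ be the pullbacks of the ample generators.
\begin{itemize}
\item In types I, II, III put $n=4,3,2$. Then $f$ blows up a smooth rational curve $R$: a quintic in $\bP^3$, a nondegenerate quintic in a smooth quadric, or a quartic in $V_5$. The flopping curve is an $n$-secant line, and $-K_Y=H+H^+$. The map $f^+$ is a blowup of the same kind, a conic bundle, or a del Pezzo fibration, respectively.
\item In type IV, $Y$ is the projectivization of a stable bundle on $\bP^2$ with $c_1=0$ and $c_2=4$, and $-K_Y=H+2H^+$.
\end{itemize}
A divisor $D$ of degree one on the flopping curve has $K_Y^2D\equiv\pm11,\pm9,\pm6,\pm5\pmod{22}$ in types I, II, III, IV.

Put $\mathsf H=\Gr(3,V\otimes\bC^2)\git\SL_2$. A subspace $\Sigma$ is unstable if it meets some $V\otimes e$ in dimension at least two, and it is stable otherwise. The variety $\mathsf H$ is smooth of dimension $12$, and the $2\times2$ minors embed it in $\Gr(3,S^2V)$ \cite{EPS87}. A net $q$ gives a net of skew forms on $V\otimes\bC^2$, and $X_q\subset\mathsf H$ is the scheme of isotropic subspaces.

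\begin{thm}[{\cite{Muk92}, \cite[Theorem 1.1, Corollary 1.2 and Section 6]{Sch01}}]\label{thm:Mukai}
Every smooth $V_{22}$ is isomorphic to some $X_q$, and $q\mapsto X_q$ is a birational map $T\git G\dashrightarrow\cM$. For general $q$, the Hilbert scheme of lines on $X_q$ is $\Gamma$.
\end{thm}

We write $\mathbb K=\bC(T)^G=\bC(\cM)$. Recall that $\lambda$ descends to an ample class on $\fMK$ \cite{Xu25}.

\begin{lem}\label{lem:CM}
Consider a $\bQ$-Gorenstein family of $\bQ$-Fano threefolds over a normal variety, whose general fiber is a smooth K-semistable $V_{22}$. Every section of $k\lambda$ on $\MK$ pulls back to a regular section on the base. A fiber is K-semistable if and only if some such section, with $k>0$, does not vanish there. In particular $H^0(\MK,k\lambda)=H^0(\cM,k\lambda)$.
\end{lem}

\begin{proof}
Let $\cX'$ be the family over a discrete valuation ring with uniformizer $t$. After a base change, there is another model $\cX$ with K-semistable central fiber $X$. Choose a basis $s_1,\dots,s_d$ of $H^0(\cX,-mK)$ such that the sections $t^{a_i}s_i$ form a basis of $H^0(\cX',-mK)$. Put $D=\frac1{md}\sum\dv s_i$.

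The divisor $D|_X$ is of basis type. By inversion of adjunction, $(\cX,X+c_mD)$ is log canonical for constants $c_m\to1$. Let $v$ be the order along the central fiber of $\cX'$, and let $a$ be its log discrepancy for $(\cX,X)$. Then $v(D)=a-\frac1{md}\sum a_i$, so $\lim\frac1{md}\sum a_i\ge0$. This says that $\lambda(\cX)\subset\lambda(\cX')$ as lattices in the same line, which proves regularity.

At a K-semistable fiber some section is nonzero, by ampleness. A K-unstable fiber has a special test configuration with negative Futaki invariant. Apply the first assertion to the normalization of the $V_{22}$ component of the stack of all $\bQ$-Fano threefolds. Each section then restricts to a regular $\bG_m$-invariant section over the test configuration. If it were nonzero, its order at the origin would be a positive multiple of the Futaki invariant, which is absurd.

The last assertion now follows from Theorem \ref{thm:KLPZ}.
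\end{proof}

\subsection{Nets of quadrics}

A net is $\SL(V)$-semistable exactly when $\Gamma\ne0$ \cite{Wal78}. Hence $\Gamma\colon T\to\bP^{14}$ is finite. If $\Gamma(o)\ne0$, we may arrange that $q(o)=\mathrm{Id}$. This \emph{chart} of $T$ is the space of pairs of symmetric matrices $(A,B)$ modulo $\mathrm O_4$.

We represent each point of $T$ by an orthogonal sum $\bigoplus q_i$ of simple nets. The list of their sizes $d_i$ is its \emph{type}. Let $T_{3,1}$ and $T_{2,2}$ be the closures of the loci of these types, and let $T_\star$ be the locus of nets with a member of rank at most $1$. These sets are irreducible, of dimensions $11$, $10$ and $10$.

If the $q_i$ are pairwise non-isomorphic, Luna's slice theorem gives the \'etale local model
\begin{equation}\label{eq:slice}
\Big(T_0\oplus\bigoplus_{i<j}T_{ij}\Big)\Big/\{\pm1\}^k,\qquad\dim T_{ij}=d_id_j,
\end{equation}
where $(\varepsilon_i)$ acts trivially on $T_0$ and by $\varepsilon_i\varepsilon_j$ on $T_{ij}$. At a general point of $T_{2,2}$, respectively $T_{3,1}$, half the order of vanishing along $T_0$ is a valuation. We call it $v_\I$, respectively $v_\II$.

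For $0\neq v\in V$, let $v^\perp\subset V$ be the annihilator of $q(N)v$. If $q$ is simple, then $\dim v^\perp\le2$; equivalently, no two members have a common vertex. Moreover, no plane of $V$ is isotropic for the whole of a simple net.

A regular net has finitely many members of rank $2$. Indeed, a pencil of such members has a common vertex. A smooth conic of such members makes the cokernel of $q$ a rank two bundle on $\bP^1$, which splits.

The invariant $\Lambda$ is the Pfaffian of the skew $12\times12$ system of equations
\begin{equation}\label{eq:kernel}
q(x)k(y)=q(y)k(x),\qquad k\colon N\to V\text{ linear}.
\end{equation}
In a chart its solutions are $k(x)=q(x)u$ with $u\in\ker\kappa$. Block elimination shows that $M(x)$ is, up to sign, the Pfaffian adjugate of this system contracted twice with $x$. So $M$ is a covariant of degree $5$, and \eqref{eq:Theta} gives
\begin{equation}\label{eq:identity}
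q(x)M(y)q(x)=q(y)M(x)q(y),\qquad\Theta(x,x)=2\Lambda\Gamma(x).
\end{equation}

In type $(2,2)$ one has $\Lambda\ne0$ and $\Theta\propto Q_1\cdot Q_2$, where $Q_i=\det q_i$. If $q=q'\oplus l$ with $l$ a linear form, then
\begin{equation}\label{eq:split}
M(z)=l(z)\,k(z)\wedge e_4,
\end{equation}
where $k$ solves \eqref{eq:kernel} for $q'$. Thus $\Theta$ vanishes at such a net, and its first order variation vanishes on $\{l=0\}\times\{l=0\}$.

\begin{lem}\label{lem:base}
The zero locus of $\Theta$ in $T$ is $T_{3,1}\cup T_\star$. If $q(p)$ has rank at most $2$, then $M(p)=0$. Up to a nonzero constant, $\det\Theta=I_{30}^2$.
\end{lem}

\begin{proof}
The form $\kappa$ vanishes on $\ker A$. If $A$ has rank at most $2$, this gives $A\kappa^*A=0$. The vanishing of $\Theta$ on $T_\star$ is checked in Lemma \ref{lem:generic} below.

Suppose that $q$ is simple and $\Theta=0$. Then $P=\ker\kappa$ is a plane, and $M(z)=\bigwedge^2q(z)P$. Since $\Theta(o,z)=0$, the pencil of maps $P\to V/P$ spanned by $A$ and $B$ is singular.

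If this pencil has no common kernel, there is a basis $u,v$ of $P$ with $Av,Bu\in P$ and $Au\equiv Bv\not\equiv0$ modulo $P$. As $A$ and $B$ commute on $P$, the space $P+\bC Au$ is invariant, a contradiction. So the pencil has a common kernel vector $u$. After a change of basis of $N$, we have $Au=0$ and $P=\langle u,Bu\rangle$. Then $A$ kills $u$, $Bu$ and $B^2u$. These are independent by simplicity, so $q\in T_\star$.

By a theorem of Toeplitz, $\Lambda$ is irreducible and its general zero is $\sum_{i=1}^5l_iv_i^2$ on $V=\{\sum v_i=0\}$; see \cite[Section 4]{Ott07}. Here $\Gamma=\sum_i\prod_{j\ne i}l_j$. The solutions of \eqref{eq:kernel} are $k=(c_il_i)_i$ with $\sum c_il_i=0$. They map the line $l_i=0$ into the hyperplane $v_i=0$. So $\Theta(x,y)=C(x\wedge y)$, where $C$ is the smooth conic through the five points $l_i$.

This $\Theta$ is nondegenerate. Hence $\det M$ is a nonzero polynomial of degree $30$, and it is divisible by $I_{30}$.
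\end{proof}

Write $D_\III=\{I_{30}=0\}$ and $D_\IV=\{\Lambda=0\}$, and use the same names for strict transforms. Invariants of degree $d$ have class $\frac d4h$, and $\PGL(V)$ acts freely in codimension one. Therefore
\begin{equation}\label{eq:KT}
-K_T\sim_\bQ\tfrac{15}2h\sim_\bQ D_\III .
\end{equation}
The next lemma is the familiar local structure of spin moduli \cite{Cor89}.

\begin{lem}\label{lem:nodal}
Suppose that $\Gamma$ is nodal. Take local coordinates on $\bP^{14}$ which include smoothing parameters $\tau_i$ of the nodes. At each node where $q$ has rank $2$, replace $\tau_i$ by $x_i=\sqrt{\tau_i}$. The result is a coordinate system on the slice, in which $D_\III=\{\prod x_i=0\}$.
\end{lem}

\begin{proof}
Near a node of rank $2$, the nearby nets reduce to $\left(\begin{smallmatrix}\xi&x_i\\x_i&\eta\end{smallmatrix}\right)$, where $\xi,\eta$ are coordinates on the plane and $x_i$ is a function on the slice. So $\tau_i=x_i^2$ up to a unit, and $T\to\bP^{14}$ ramifies along $D_\III$. By \eqref{eq:KT}, the ramification divisor has class $\frac{15}2h$, so it equals $D_\III$. Hence the Jacobian of the new functions is a unit.
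\end{proof}

\section{Boundary divisors and the CM line bundle}\label{sec:boundary}

\subsection{Singularities of $X_q$}

\begin{prop}\label{prop:sing}
For a regular net, $X_q$ is a normal threefold with $cA$ singularities. If no member is tangential, its singularities are nodes: one if $\Lambda=0$, and at most one more for each member of rank $2$.
\end{prop}

\begin{proof}
Let $\Sigma=\langle s_1,s_2,s_3\rangle$ be stable and isotropic. It contains no subspace $v\otimes\bC^2$, since it would then lie in $v^\perp\otimes\bC^2$ and be unstable.

The scheme $X_q$ is given by the nine equations $\omega(s_i,s_j)=0$. A relation among their differentials is a triple of forms in the net with $\omega_i(s_j,\cdot)=\omega_j(s_i,\cdot)$. Its \emph{rank} is the dimension of the span of the $\omega_i$. After changing the basis of $\Sigma$, we may assume that the nonzero $\omega_i$ are independent. Rank two would give a common vertex, so it does not occur.

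\emph{Suppose that there is a relation $(\omega_1,0,0)$.} Then $\Sigma_2=\langle s_2,s_3\rangle$ lies in $\ker\omega_1=P\otimes\bC^2$, where $P$ is the kernel of a member of rank $2$. We have $s_1\notin\ker\omega_1$, as otherwise $P$ would be isotropic for the net. Complete $\omega_1$ to a basis $\omega_1,\omega',\omega''$ of the net.

We claim that the four functionals $\omega'(s_i,\cdot)$ and $\omega''(s_i,\cdot)$, for $i=2,3$, are independent. A dependence gives a solution $k_1\otimes e_1+k_2\otimes e_2$ of \eqref{eq:kernel} with values in $\Sigma_2$. Its values span $\Sigma_2$, because there is no common vertex. By stability, $k_1$ and $k_2$ are independent. So $q(N)\ker\kappa\subset P$, and $P=\ker\kappa$ is invariant, a contradiction.

Hence the four equations $\omega'(s_1,s_i)=\omega''(s_1,s_i)=0$ can be solved by varying $s_1$. Any relation involves only the other five equations, so it has rank at most two, and thus rank one. It is then proportional to the given relation. So $X_q$ has a hypersurface singularity at $\Sigma$.

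The quadratic part is $\omega_1(\dot s_2,\dot s_3)$, restricted to the Zariski tangent space. On the subspace $\omega_1(s_1,\dot s_2)=\omega_1(s_1,\dot s_3)=0$ this form has rank $4$, and its radical contains $(\ker\omega_1)^2$. Two linearized equations remain. On $(\ker\omega_1)^2$ they have rank $r=\dim q(N)|_P\geq1$, because $\Sigma_2\ne v\otimes\bC^2$. So the quadratic part has rank at least $2r$, and $r=2$ unless the member is tangential.

The plane $\Sigma_2$ moves in a linear section of $\Gr(2,4)$ of codimension $r$, which is irreducible when $r=2$. The vector $s_1$ moves in a $\bP^1$. Modulo $\SL_2$, this gives at most one point if $r=2$, and at most a curve if $r=1$.

\emph{Suppose that all nonzero relations have rank three.} Then they are proportional. The space $\Sigma$ is the image of $k_1\otimes e_1+k_2\otimes e_2$, where $k_1,k_2$ is a basis of solutions of \eqref{eq:kernel}. Conversely, when $\Lambda=0$ this image is isotropic, and by regularity it is three-dimensional and stable. The quadratic part is a form of rank $20$ on $\bC^{24}$, restricted to a subspace of codimension $8$. It has rank at least $4$, so the point is a node.
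\end{proof}

Thus the $X_q$ with $q$ regular form a flat family of Gorenstein canonical $V_{22}$.

For general $q\in D_\III$ the node can be written down. There is a basis $v,w$ of $P$ with $v^\perp=\langle w,w'\rangle$ and $w^\perp=\langle v,v'\rangle$. The node is $\langle vw,vw',v'w\rangle\in\Gr(3,S^2V)$.

\subsection{The curve of lines}

\begin{lem}\label{lem:lines}
The Hilbert scheme of lines on a one-nodal $V_{22}$ is a curve. If it has a component of geometric genus at least two, then the threefold has type {\rm III} or {\rm IV}, and its automorphism group is finite.
\end{lem}

\begin{proof}
Both $H$ and $H^+$ are nonnegative on the strict transform of a line. So in types I--III, a line is either a fiber over $R$, or an $(n-1)$-secant line contracted by $f^+$.

In type I the secants are parametrized by $\bP^1$. In type II, let $\gamma$ parametrize $R$ and let $b$ be the bilinear form of the quadric. The secants lie on the plane cubic
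\begin{equation}\label{eq:cubic}
b(\gamma(s),\gamma(t))/(s-t)^2=0\quad\text{in }S^2\bP^1=\bP^2 .
\end{equation}
In type III they form a curve in the plane of lines of $V_5$. In type IV, lines correspond to jumping lines of the bundle, which form a curve in the dual plane.

In the last two cases $\Aut^0(X)$ acts faithfully on the plane. It is therefore trivial if it preserves a curve of genus at least two.
\end{proof}

\begin{prop}\label{prop:open}
There is an open set $T^\circ\subset T\git G$, with complement of codimension at least two, on which $q\mapsto X_q$ is an open immersion into $\cM$. The only divisors missed by the image are $\Delta_\I$ and $\Delta_\II$.
\end{prop}

\begin{proof}
Start with the nets outside $D_\III\cap D_\IV$ whose discriminant has at most one node and no automorphisms. Then $X_q$ has at most one node.

Suppose that $q(x)$ has rank $3$, with vertex $v$. The spaces $v\,v^\perp+\bC g$, where $g\in V v^\perp$ is apolar to $q$, form a linear subspace $L_x\subset X_q$ of positive dimension. It is a line, because $X_q$ contains no plane. It determines $v$, and hence $x$.

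So $x\mapsto L_x$ maps $\Gamma$ birationally onto a component of the curve of lines. The two branches at a node of rank $3$ are the only points of the normalization that are identified. The two branches at a node of rank $2$ are among the finitely many lines of the family through the singular point $\langle vw,vw',v'w\rangle$. Thus $X_q$ determines $\Gamma$, and hence $q$, up to finitely many choices.

Smooth $V_{22}$ with infinite automorphism group have at most one modulus \cite{KPS18}, so we may discard them. By Lemma \ref{lem:lines}, the morphism to $\cM$ is now quasi-finite. It is an open immersion by Theorem \ref{thm:Mukai} and Zariski's main theorem.

By Lemma \ref{lem:lines} again, $D_\III$ and $D_\IV$ map to $\Delta_\III$ and $\Delta_\IV$ in some order. A divisor of smooth threefolds pulls back to a nonempty divisor of nets by Theorem \ref{thm:Mukai}, so it is not missed.
\end{proof}

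In particular, the boundary generates $\mathrm{Pic}(\cM)_\bQ$.

\subsection{Three threefolds with a torus action}

By \eqref{eq:KT}, there is a rational $m$-canonical form $\Omega$ on $T^\circ$ with divisor $-mD_\III$.

\begin{prop}\label{prop:classes}
The divisors $D_\III$ and $D_\IV$ correspond to $\Delta_\III$ and $\Delta_\IV$, respectively. On $\cM$ one has
\begin{gather*}
\dv(I_{30}/\Lambda^5)=2\Delta_\I-\Delta_\II+\Delta_\III-5\Delta_\IV,\qquad
\dv\Omega=-m(\Delta_\I+\Delta_\II+\Delta_\III),\\
2\lambda\sim_\bQ25\Delta_\II+5\Delta_\III+93\Delta_\IV .
\end{gather*}
\end{prop}

\begin{proof}
Let $S$ be the blowup of $\bP^2$ in $d$ general points, with the usual classes $l,e_i$. Put $P_+=l$ and $P_-=-2K_S-l-F$, where $F$ is a smooth curve as in the table. The nef class $P_-$ contracts exactly the disjoint $(-1)$-curves $c_j$.
\[
\begin{array}{c|c|c|c}
d&F&P_-&c_1,c_2,\dots\\\hline
5&0&5l-2\sum e_i&2l-\sum e_i\\
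4&(l-e_1-e_2)+(l-e_1-e_3)&3l-e_2-e_3-2e_4&e_1,\ l-e_2-e_4,\ l-e_3-e_4\\
3&3l-e_1-e_2-2e_3&2l-e_1-e_2&e_3,\ l-e_1-e_2
\end{array}
\]
Take the $\bP^1$-bundle over $S$ with disjoint sections $S_\pm$, where $S_+$ has normal bundle $K_S+P_+$. Let $Y$ be its blowup along $F\subset S_-$. In $Y$ the sections have normal bundles $N_\pm=K_S+P_\pm$, and $\bG_m$ acts on these with weights $\pm1$. We have $-K_Y=S_++S_--K_S$, which restricts to $P_\pm$ on $S_\pm$.

Checking invariant curves shows that $-K_Y$ is nef, and that it is trivial exactly on $e_i\subset S_+$ and $c_j\subset S_-$. These curves have normal bundle $\cO(-1)^2$. The volume is $2K_S^2-K_S(P_++P_-)+P_+^2+P_-^2=22$. So the anticanonical model $X$ is nodal. The smoothing directions of the nodes $e_i$ have weight $1$, and those of the nodes $c_j$ have weight $-1$.

Let $\phi$ be the fiber class, and let $g_j$ be the exceptional fiber over the component $F_j$ of $F$. A curve class $\gamma$ on $S$ has copies $\gamma_\pm$ on $S_\pm$, and
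\begin{gather*}
\gamma_-=\gamma_+-(N_+\gamma)\phi-\textstyle\sum(F_j\gamma)g_j,\\
K_Y^2=(P_+-K_S)_++(P_--K_S)_-+K_S^2\,\phi .
\end{gather*}
It follows that $l,e_i\subset S_+$ and $c_j\subset S_-$ form a basis of $H_2(Y,\bZ)$. So $X$ has Picard rank one and lies in $\cM$.

The divisor dual to a node in this basis is Cartier at the other nodes, so it survives when they are smoothed. Hence the type of a node is given by its coefficient in $K_Y^2$, up to sign and modulo $22$. The weight of $\cO(\Delta_i)$ at $X$ is the sum of the weights of the nodes of type $i$. We obtain the first three columns of the next table.
\[
\begin{array}{c|l|c|c|c}
d&K_Y^2&\Delta_\I,\dots,\Delta_\IV&\lambda&-K_\cM\\\hline
5&22l-9\sum e_i-5c_1&0,5,0,-1&16&5\\
4&22l-11e_1-9e_2-9e_3-16e_4+9c_1-6c_2-6c_3&1,1,-1,0&10&1\\
3&22l-16e_1-16e_2-13e_3+11c_1-13c_2&-1,0,2,0&5&1
\end{array}
\]
For $0\le j\le k$, the part of $H^0(-kK_Y)$ of weight $\pm j$ is $H^0(S,jP_\pm-(k-j)K_S)$. Integrating shows that $\lambda$ has weight $-2K_S(P_--P_+)+3(P_-^2-P_+^2)$. This is the fourth column.

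The weight of $-K_\cM$ is the sum of the weights of the nodes, minus the weight of $\det R\Gamma(T_Y)$. The relative tangent sheaf of $Y\to S$ is $\cO(S_++S_-)$. So the nonzero weights of $R\Gamma(T_Y)$ are $\pm1$, with multiplicities $\chi(N_\pm)$. These vanish, except that $\chi(N_-)=1$ for $d=5$. This gives the last column.

A principal divisor has weight zero. So the coefficients of $\dv(I_{30}/\Lambda^5)$ are proportional to $(2,-1,1,-5)$. The last two are $1$ and $-5$ in some order, which proves the first two assertions. The remaining formulas follow by solving the linear equations given by the table, since the last two coefficients of $\dv\Omega$ are known.
\end{proof}

\subsection{The divisors of types I and II}

\begin{lem}\label{lem:limit}
Consider a general smoothing of a general one-nodal $V_{22}$ of type {\rm I} or {\rm II}. The stable model of the curves of lines has smooth total space. Its central fiber is a transverse union of two smooth conics in type {\rm I}, and of a smooth cubic and a line in type {\rm II}.
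\end{lem}

\begin{proof}
The curve of lines on the central fiber consists of $R$ and the curve $R'$ of $(n-1)$-secants. We first check that $R'$ is irreducible of genus $4-n$, and that the flopping line meets $R$ in $n$ distinct points $p_i$.

In type I this is clear: $R$ is parametrized by $\gamma=(f_0,f_1,sg,tg)$, with general binary forms of degrees $5,5,4$.

In type II, formula \eqref{eq:cubic} identifies the quadrics through the rational normal quintic with plane cubics. Our quadric is general among the singular ones, which are cut out by an equation of degree $6$. The discriminant of cubics is irreducible of degree $12$, so the cubic is smooth. Every smooth nondegenerate rational quintic in $\bP^4$ lies on exactly four independent quadrics. So $R$ is a general such quintic, and its trisecant meets it in distinct points.

Let $\cH$ be the Hilbert scheme of lines in the smooth total space $\cX$, and let $t$ be the parameter on the base. General members of $R$ and $R'$ have normal bundle $\cO\oplus\cO(-1)$. Hence $\cH$ is a local complete intersection surface, flat over the base. Its central fiber is reduced and connected, of arithmetic genus three.

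Let $\ell$ be the line over $p_i$. It passes through the node, where $dt|_\ell$ has a simple zero. So $dt$ maps $N_{\ell/\cX}$ onto $\cO(-1)$. The kernel contains the normal bundle $\cO\oplus\cO(-1)$ of the strict transform of $\ell$ in $Y$. Thus $H^1(N_{\ell/\cX})=0$, and $\cH$ is smooth at $\ell$.

After the flop, $f^+$ contracts $\ell$, so $\ell\in R\cap R'$. Since $(4-n)+(n-1)=3$, the two components are smooth and meet transversally at exactly these $n$ points.

It remains to see that this stable curve is not hyperelliptic, so that its canonical map is an embedding. Only type I needs an argument. The annihilator of $\langle f_0,f_1,sg,tg\rangle$ is the pencil
\[
\textstyle\big\{\sum\alpha_i\,\mathrm{ev}_{p_i}\ :\ \sum\alpha_i\gamma(p_i)=0\big\}.
\]
A trisecant gives a member of this pencil. By Sylvester's theorem on binary quintics, this identifies $R'$ with the pencil, and the four nodes become the members with some $\alpha_i=0$. Their cross-ratio is that of the points $\gamma(p_i)$ on the flopping line. For general $f_0,f_1$ it differs from the cross-ratio of the $p_i$ on $R$.
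\end{proof}

\begin{prop}\label{prop:valuations}
On $\mathbb K$ one has $\ord_{\Delta_\I}=v_\I$ and $\ord_{\Delta_\II}=v_\II$.
\end{prop}

\begin{proof}
General threefolds of these types have finite automorphism groups. By Lemma \ref{lem:limit}, each of the two valuations is centered on $T\git G$ at a nodal quartic, and takes the value $1$ on every node parameter $\tau_i$. By Proposition \ref{prop:classes}, it is a log canonical place of $(T\git G,D_\III)$.

By Lemma \ref{lem:nodal}, this pair has simple normal crossings on an orbifold chart. So the valuation is monomial in the $x_i$. It follows that all nodes have rank $2$, and that every $x_i$ has value $\frac12$. The cokernel of $q$ then splits along the two components of $\Gamma$, so $q$ has type $(2,2)$ or $(3,1)$.
\end{proof}

\section{The GIT model}\label{sec:GIT}

\subsection{The first blowup}

The scalar $\sigma$ is a section of $\theta-h$ on $W$. Its divisor is Cartier and $\pi$-ample.

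\begin{lem}\label{lem:generic}
Exactly one exceptional divisor $E_\II$ dominates $T_{3,1}$, and exactly one exceptional divisor $E_\star$ dominates $T_\star$. Neither is contained in $\{\sigma=0\}$. One has $\ord_{E_\II}=v_\II$ and $v_\II(\Theta)=v_\II(\Lambda)=\frac12$. The divisor $E_\star$ is unstable.
\end{lem}

\begin{proof}
At a general point of $T_{3,1}$, the linear part of $\Theta$ on $T_{12}$ has determinant $(x_1x_2x_3)^2$, by Lemmas \ref{lem:base} and \ref{lem:nodal}. It is therefore injective. Taking $A$ diagonal shows that the linear part of $\Lambda=\kappa_{12}\kappa_{34}-\kappa_{13}\kappa_{24}+\kappa_{14}\kappa_{23}$ is nonzero. This proves the assertions on $E_\II$.

Near a general point of $T_\star$, write $V=\bC e_0\oplus\bC^3$ and
\[
A=\begin{pmatrix}1&0\\0&\delta\end{pmatrix},\qquad B=\begin{pmatrix}c&b^t\\b&B'\end{pmatrix},
\]
where $\delta$ is small and $b$ is a cyclic vector of $B'$. Let $k$ be the axial vector of $[B',\delta]$. For $z=(s,r,t)$ put $q'(z)=s+tB'$.

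At $\delta=0$, the bivector $M(z)$ lies in $\bigwedge^2\bC^3$ and has axial vector $\adj q'(z)\,b$. So $\Theta=0$ there. To first order in $\delta$, and up to the signs of the terms, the $e_0$-component of $M(z)$ is
\[
n(z)=(s+r+tc)\,q'(z)k+t^2(b\cdot k)\,b+t\,q'(z)(b\times\delta b).
\]
The linear part of $\Theta(z,z')$ is the symmetrization of $n(z)\cdot\adj q'(z')\,b$.

Suppose that this linear part vanishes. The coefficient of $r$ gives $k=0$, so $\delta$ is a polynomial in $B'$. Putting $z'=o$ then gives $\det(b,B'b,\delta b)=0$, so $\delta\in\langle1,B'\rangle$. Hence the differential of $\Theta$ has rank $4$, and $W$ is generically the ordinary blowup of $T_\star$.

The linear part of $\Lambda$ is $\pm b\cdot k$, which is nonzero. On $E_\star$, both $\Gamma$ and $\Theta$ have total degree at most one in $r$. So the weights $(-1,2,-1)$ on $(s,r,t)$ destabilize.
\end{proof}

Let $\overline D\subset\bP^{14}\times\bP^5$ be the image of $D_\IV\subset W$ under the finite map $(\Gamma,C)$. By the proof of Lemma \ref{lem:base}, it is the closure of the L\"uroth quartics $\sum_i\prod_{j\ne i}l_j$, each paired with the conic through the $l_i$.

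\begin{lem}\label{lem:poncelet}
\begin{enumerate}
\item If $(\Gamma,C)\in\overline D$ and $C=p\,p'$ with $p\ne p'$, then $\Gamma$ is singular at $p$ or at $p'$.
\item Let $D'\subset\overline D$ be a $G$-invariant prime divisor, all of whose quartics contain a line or have a triple point. Then $D'$ dominates the locus of quartics containing a line, or the locus of quartics with a triple point.
\end{enumerate}
\end{lem}

\begin{proof}
We distinguish cases by the rank of $C$.

\emph{Rank three.} Identify the plane with $S^2\bP^1$ by $(x:z:y)=(1:s+t:st)$. The Bezoutian $(f(s)g(t)-f(t)g(s))/(t-s)$ identifies $\bigwedge^2$ of binary quintics with plane quartics. The fiber of $\overline D$ is then $\Gr(2,6)$, with Pl\"ucker coordinates $p_{ij}$ for $0\le i<j\le5$.

Pencils with a base point give the quartics $l_5\sum_{i\le4}\prod_{j\le4,\,j\ne i}l_j$. A general cubic is the Hessian of a sum of four cubes, so these quartics dominate the first locus in (2).

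A general pencil in any other hypersurface of $\Gr(2,6)$ is a cover of degree $5$ with at least seven branch points. At least six of them are simple, so the monodromy group is $S_5$. The quartic is birational to the curve of unordered pairs in the fibers. This is an irreducible cover of $\bP^1$ of degree $10$, with ramification at least $22$. Its genus is at least two, so the quartic has neither a line nor a triple point.

\emph{Rank two.} Rescale by $z=\varepsilon(s+t)$ and let $\varepsilon\to0$. The conics form a pencil transverse to the rank two orbit. So the limit of the Grassmannians is the whole fiber over $C=p\,p'$, where $p,p'$ are the points $y=z=0$ and $x=z=0$.

Let $\gamma_{ij}$ be the coefficient of $x^{5-j}y^iz^{j-i-1}$. Then $p_{ij}=\varepsilon^{j-i-1}(\gamma_{ij}+O(\varepsilon^2))$. In the limit, the Pl\"ucker relations give $\gamma_{ab}\gamma_{cd}=0$ for $a<b<c<d$. So the intervals $[i,j]$ with $\gamma_{ij}\ne0$ have a common point $m$, and by symmetry we may assume that $m\le2$. Then $\Gamma$ has degree at most two in $y$, which proves (1).

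The matrix $(\gamma_{ij})_{i\le m\le j}$, with $\gamma_{mm}=0$, has rank at most two, since it is a limit of rescaled blocks of $(p_{ij})$. The fiber of $D'$ has dimension $8$, which excludes $m=0$. For $m=1$ we get the $\bP^8$ of quartics with a triple point at $p'$. For $m=2$ we get an irreducible variety of dimension $8$. It contains the genus two curves $zg_3(x,z)+y^2g_2(x,z)$, so it is excluded.

\emph{Rank one.} The fibers of $D'\to\bP^{14}$ now lie in the Veronese surface. If the image has dimension $11$, it is the first locus in (2). Otherwise the fibers are the whole surface. Choosing $C=o^2$ with $\Gamma(o)\ne0$ and degenerating, we find that $(l^4,o^2)\in\overline D$ with $l(o)\ne0$.

Every $\mathrm{SO}_3$-invariant of degree $d$ of a quartic is a combination of complete contractions with the conic. So it extends to all pairs, and its value at $(l^4,C)$ is a constant times $C(l)^{2d}$. Hence each invariant that vanishes on the cone over $\Gr(2,6)$ also vanishes at $(s+t)^4$. This quartic has a closed orbit, so it lies on the cone. But its coordinates are $p_{05}=1$, $p_{14}=3$ and $p_{23}=2$, a contradiction.
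\end{proof}

\begin{prop}\label{prop:first}
One has $\{\sigma=0\}=D_\IV$, and the only exceptional divisors of $\pi$ are $E_\II$ and $E_\star$.
\end{prop}

\begin{proof}
Suppose that an exceptional divisor meets $D_\IV$ in codimension two. By Lemmas \ref{lem:base} and \ref{lem:poncelet}, it dominates $T_{3,1}$ or $T_\star$. So it is $E_\II$ or $E_\star$.

It follows that the exceptional part of $\{\sigma=0\}$ meets $D_\IV$ in codimension at least three. A Cartier divisor on a normal variety is locally connected in codimension one \cite[XIII, 2.1]{SGA2}. So the exceptional part is disjoint from $D_\IV$. It is then an effective, exceptional, $\pi$-nef Cartier divisor, and it vanishes by the negativity lemma.

Thus $D_\IV$ is Cartier and $\pi$-ample. It therefore meets every exceptional divisor in codimension two.
\end{proof}

The preimage of the zero locus of $\Theta$ is therefore $E_\II\cup E_\star$. Over $T\setminus T_\star$, the variety $W$ is the relative Proj of the valuation ideals of $v_\II$.

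\subsection{The second blowup}

Let $\fb\subset\cO_W$ be the ideal of $3\times3$ minors of $\Theta$, and let $Z'\supset Z$ be its zero set. On $Z'$ we have $\Theta=Q_1\cdot Q_2$, so $\sigma\ne0$ and $\Gamma=Q_1Q_2$. Hence $Z'$ is finite over the normal variety $S^2\bP^5$ of matrices of rank at most two, and $Z$ maps isomorphically onto it.

A quartic is unstable exactly when it has a triple point or is a cubic with an inflectional tangent. So a point of $Z'$ is semistable exactly when $Q_1Q_2$ has no triple point. Such points do not lie over $T_\star$.

\begin{lem}\label{lem:second}
Over $W^{\sst}$, the divisor $E$ is prime and $\ord_E=v_\I$.
\end{lem}

\begin{proof}
We work \'etale locally along $Z^{\sst}$. In type $(2,2)$ with $Q_1\ne Q_2$, we blow up the vertex of $\bC^4/\pm1$.

If $Q_1=Q_2$, the slice is $\bC^5\otimes S^2\bC^2$ modulo $\mathrm O_2$. This is the product of $\bC^5$ with the symmetric $5\times5$ matrices of rank at most two, and $Z$ is the locus of rank at most one. The blowup of this locus is the symmetric square of the tautological bundle on $\Gr(2,5)$. Its exceptional divisor is given by the determinant, and is prime.

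In type $(1,1,1,1)$, consider the point of $Z$ with $\Theta=l_1l_2\cdot l_3l_4$. Let $x_{ij}$ be coordinates on the spaces $T_{ij}$ of \eqref{eq:slice}. Call $x_{13},x_{14},x_{23},x_{24}$ the \emph{crossing} variables. By Proposition \ref{prop:first}, the point has an affine toric neighborhood. Its ring is spanned over $\bC[T_0]$ by the monomials $\prod x_{ij}^{m_{ij}}$ such that the crossing exponents are nonnegative, and every $\sum_jm_{ij}$ is even and nonnegative. The ideal of $Z$ is the part of positive degree in the crossing variables.

Over its degree zero part $\bC[T_0,x_{12}^2,x_{34}^2]$, this ring is generated by the ten monomials of the shapes
\begin{equation}\label{eq:gens}
x_{13}^2,\qquad\frac{x_{13}x_{14}}{x_{34}},\qquad\frac{x_{13}x_{23}}{x_{12}},\qquad\frac{x_{13}x_{24}}{x_{12}x_{34}} .
\end{equation}
To factor a monomial, first pair $x_{13}$ with $x_{24}$ and $x_{14}$ with $x_{23}$ as often as possible. Then pair the two remaining variables. An even power of one variable is left.

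All the generators \eqref{eq:gens} have the same degree. So the exceptional divisor is the Proj of a domain. Type $(2,1,1)$ is the same, with only $x_{12}$ allowed in denominators.
\end{proof}

On $\hW^{\sst}$ we therefore have
\[
E_\II\sim_\bQ5h-2\theta,\qquad D_\III\sim_\bQ3\theta-2E,\qquad D_\IV\sim_\bQ\theta-h .
\]
Put $L_a=16h+29\theta-aE$. Then
\begin{equation}\label{eq:L5}
25E_\II+5D_\III+93D_\IV\sim_\bQ2L_5 .
\end{equation}

\subsection{The ideal of minors}

To produce sections of $L_a$, we compare $\fb$ with the ideal $I_Z$. Call a point of $W^{\sst}$ \emph{good} if these two ideals have the same integral closure near it.

\begin{lem}\label{lem:clifford}
No point of $Z'^{\,\sst}$ lies over a simple net. Points of type $(2,2)$ with $Q_1\ne Q_2$ are good.
\end{lem}

\begin{proof}
Work over $\bC$ or over the dual numbers, with $\kappa$ invertible. Suppose that $v$ is a unimodular vector with
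\begin{equation}\label{eq:cliff}
q(x)\kappa^{-1}q(x)\,\kappa v=Q(x)\,v
\end{equation}
for a quadratic form $Q$. After adding scalars to $A$ and $B$, we have $Q=x_0^2-\beta(x_1,x_2)$. For $U\in\langle A,B\rangle$, comparing coefficients gives $(U\kappa+\kappa U)v=0$ and $U^2v=\beta(U)v$.

The commutators of $U^2$ with $A$ and $B$ are multiples of $U\kappa+\kappa U$. So $U^2-\beta(U)$ also kills $Av$ and $Bv$. It follows that $\langle v,Av,Bv,ABv\rangle$ is invariant, and is a module over the Clifford algebra of the binary form $\beta$.

Suppose that $q$ is simple and lies under $Z'^{\,\sst}$. Then $\Lambda\ne0$ by Lemma \ref{lem:base}. The Pl\"ucker form has rank at most two on the span of the $M(x)$. So this span is orthogonal to an isotropic plane. This means that there are $\varphi\in V^*$ and $v\in V$, both nonzero, with $M(x)\varphi\in\bC v$ for all $x$, which is \eqref{eq:cliff}. But simple modules over the Clifford algebra have dimension at most two, a contradiction.

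In type $(2,2)$, deform $q$ in a direction $\xi\in T_{12}$. To first order,
\[
M=m_1\omega_1+m_2\omega_2+\varepsilon\nu,
\]
where $m_i\propto Q_i$, $\omega_i\in\bigwedge^2V_i$ and $\nu(x)\in V_1\otimes V_2$. After changing the splitting of $V$, the coefficients of $\nu$ lie in a complement of $\langle Q_1,Q_2\rangle$. The ideal $\fb$ is generated by a Schur complement of $\Theta$, whose leading term is $\varepsilon^2\,\nu\wedge\nu$. It suffices to show that $\nu\wedge\nu=0$ forces $\xi=0$.

If $\nu\wedge\nu=0$, then after possibly exchanging the summands, $\nu$ takes values in $v\otimes V_2$ for some $v\in V_1$. A covector killing $v$ and $V_2$ gives \eqref{eq:cliff} over the dual numbers. The Clifford algebra is now a matrix algebra, so $V_1$ lifts to an invariant direct summand. The net splits to first order, and $\xi=0$.
\end{proof}

\begin{lem}\label{lem:special}
Suppose that a point of $W$ has $\Theta=xl\cdot Q+c\,x^2\cdot x^2$, where $x,l$ are linear forms and $lQ$ has three distinct zeros on $L=\{x=0\}$. Then its net is not the sum of $x$ and a simple net. Moreover $c=0$.
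\end{lem}

\begin{proof}
We have $\Gamma=x(lQ+cx^3)$. Let $p_1$ be the zero of $l$ on $L$, and let $p_2,p_3$ be the zeros of $Q$ on $L$.

Suppose that $q=q'\oplus x$ with $q'$ simple. Diagonalize $q'$ along $L$, so that $q'=\diag(l_1,l_2,l_3)+x\,(b_{ij})$ with $b_{ii}=0$ and $l_i(p_i)=0$. The solution $k$ in \eqref{eq:split} then has first component proportional to $b_{23}l_1-b_{12}b_{13}x$.

By Proposition \ref{prop:first}, our $\Theta$ is the first order variation of the covariant in some direction. Apply \eqref{eq:identity} to $p_1$ and a general point of $L$. It shows that the $\bigwedge^2\bC^3$-component of the variation of $M(p_1)$ is a multiple of $e_2\wedge e_3$. So $\Theta(p_1,\cdot)$ is a multiple of $x(b_{23}l_1-b_{12}b_{13}x)$. It is also a nonzero multiple of $xl$.

The cubic $lQ+cx^3$ is proportional to
\[
\det q'=l_1l_2l_3-x^2(b_{23}^2l_1+b_{13}^2l_2+b_{12}^2l_3)+2x^3b_{12}b_{13}b_{23}.
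\]
Comparing tangent lines at $p_1$ gives $l\propto l_1$, so $b_{12}b_{13}=0$. This tangent line has contact at least three, so $b_{13}^2l_2(p_1)+b_{12}^2l_3(p_1)=0$. Hence $b_{12}=b_{13}=0$, which contradicts simplicity.

Now suppose that $c\ne0$. Then the cubic is irreducible, so $q$ is simple by the first part. It is regular, and $\Lambda\ne0$. We claim that $q(p)$ has rank $2$ for $p=p_2,p_3$. Note that $\Theta(p,\cdot)=0$.

Otherwise let $v$ be the vertex of $q(p)$, and let $\Phi$ be the plane $q(N)v$. As $p$ is singular on $\Gamma$, we have $v\in v^\perp$. The bivector $M(p)$ is nonzero because $\kappa^*$ is nondegenerate, and it kills $\Phi$ by \eqref{eq:identity}. So it spans $\bigwedge^2v^\perp$.

Take a chart with $A=q(p)$, so that $\Phi=\langle v,Bv\rangle$. The equation $\Theta(p,o)=0$ says that $\kappa$ vanishes on $v^\perp$, that is, $ABv\in\Phi$. Thus $q(p)q(o)^{-1}\Phi\subset\Phi$ for every general $o$. In a fixed chart this gives $A(1+tB)^{-1}\Phi\subset\Phi$. So $\bC[B]\Phi$ lies in the three-dimensional space $A^{-1}(\Phi)$. It is a proper invariant subspace, which proves the claim.

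Finally, $\adj q|_L=g\,vv^t$ with $\deg g+2\deg v=3$. The form $g$ vanishes at $p_2$ and $p_3$, so $v$ is constant. This is a common vertex, a contradiction.
\end{proof}

\begin{lem}\label{lem:four}
Every point of $W^{\sst}$ over a diagonal net $\diag(l_1,\dots,l_4)$ with general lines is good.
\end{lem}

\begin{proof}
Use the coordinates $x_{ij}$ of Lemma \ref{lem:nodal}. The covariant $\Theta$ is odd under each sign change. So $\Theta=\sum m\,\Theta_m$ with invariant coefficients $\Theta_m$, where $m$ runs over the three \emph{matchings} $x_{ij}x_{kl}$ and the four \emph{stars} $x_{ij}x_{ik}x_{il}$. We claim that the seven values $\Theta_m(0)$ are independent.

They lie in the seven-dimensional space $\bC\Gamma\oplus S^2N$. Let $L_i=\{l_i=0\}$. Vanishing on $L_i\times L_i$ is a single linear condition on this space, and the four conditions are independent. The matchings give nonzero multiples of the forms $l_il_j\cdot l_kl_l$, which are a basis of the common solutions.

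By \eqref{eq:split}, the star at $1$ satisfies the conditions for $i=2,3,4$. Suppose that it also satisfies the condition for $i=1$. Then it is a combination of the matchings. Choose an arc on which the $x_{1j}$ have order one and the other $x_{jk}$ have order at least two, such that the terms of order three in $\Theta$ cancel. On this arc $\Theta$ vanishes to higher order than the star. This is impossible, because $\Theta^{\otimes2}$ generates $\cO(-E_\II)$, and the square of the star lies in this ideal. The claim follows.

By the claim, a point over our net with $\Theta=l_1l_2\cdot l_3l_4$ is the origin of the toric chart in Lemma \ref{lem:second}. So it lies on $Z$.

The ideal of the fiber of $W\to\bP^{20}$ through this point contains the coordinates of $T_0$ and all $x_{ij}^2$, because $\Theta$ determines $\Gamma$. It then contains the maximal ideal of $T$, since every nonconstant invariant monomial is divisible in the chart by some $x_{ij}^2$. By the claim it also contains the six ratios in \eqref{eq:gens}. So $W\to\bP^{20}$ is unramified here. As $Z\simeq S^2\bP^5$, we get $\fb=I_Z$.
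\end{proof}

\begin{cor}\label{cor:finite}
The points that are not good lie over a finite subset of $W\git G$.
\end{cor}

\begin{proof}
They form a closed invariant subset of $Z'^{\,\sst}$. By Lemma \ref{lem:clifford}, its image in the surface $S^2\bP^5\git G$ is contained in the union of the double conic and the irreducible curve of pairs with a singular member.

If this image is infinite, some point with general $\Theta=l_1l_2\cdot Q$ is not good. By Lemmas \ref{lem:clifford} and \ref{lem:special}, it has type $(2,1,1)$. Specializing $Q$ to $l_3l_4$ contradicts Lemma \ref{lem:four}.
\end{proof}

\subsection{Ampleness}

Let $U=\hW\git_{L_\epsilon}G$, and let $\rho\colon U\to W\git G$ be the natural morphism. Every $L_a$ descends to a $\bQ$-Cartier class on $U$, which is $\rho$-ample for $a>0$.

\begin{prop}\label{prop:ample}
The class $L_5$ is ample on $U$.
\end{prop}

\begin{proof}
Since $L_\epsilon$ is ample, it suffices to show that $L_a$ is nef for some $a>5$.

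Let $W'\to W$ be the normalized blowup of $\fb$, with exceptional divisor $E'$. Let $\Psi$ be the extension of $\bigwedge^3\Theta$ to $W'$. For $0<a<29/3$, the class $L'_a=16h+29\theta-aE'$ is ample, and its numerical function is
\[
\mu_a=16\mu(\Gamma)+(29-3a)\mu(\Theta)+a\mu(\Psi).
\]
By Corollary \ref{cor:finite}, the varieties $W'$ and $\hW$, and their $\epsilon$-semistable loci, agree outside finitely many fibers over $W\git G$. Since $\fb\subset I_Z$, invariant sections of multiples of $L'_a$ give sections of the same multiples of $L_a$.

It is therefore enough to prove the following claim: \emph{outside finitely many fibers, every $L'_\epsilon$-semistable point is $L'_a$-semistable for $a$ slightly larger than $5$.} Indeed, there are finitely many walls, so one value of $a$ works for all these points. Then $L_a$ is nonnegative on every curve that $\rho$ does not contract, and it is positive on the others.

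Let $w$ be $L'_\epsilon$-semistable, and suppose that the largest $a$ for which it is semistable satisfies $a\le5$. Let $w_0$ be its polystable limit for this $a$. Some limit of $w$ is fixed by a one-parameter subgroup that acts trivially on $L'_a$ and nontrivially on $\cO(E')$. That limit lies on $E'$ and has unstable $\Gamma$. The same then holds for $w_0$.

So at $w_0$ we have $\Theta=Q_1\cdot Q_2$, and $\Gamma$ has a triple point. Put this point at $(1:0:0)$, and give $x,y,z$ the weights $2,-1,-1$. Then $\mu(\Gamma)=\mu(\Theta)\in\{-1,-4\}$. One always has $\mu(\Psi)\le12$, so the value $-4$ would give $\mu_a<0$. Hence the value is $-1$, and $\Theta$ has rank two.

At a point of rank two, $\Psi=\bigwedge^2\Theta\wedge\Theta'$ for some $\Theta'\in S^2(S^2N^*)$. So $\mu(\Psi)\le-2+8=6$, and
\[
0\le\mu_a\le-(45-3a)+6a=9(a-5).
\]
Thus $a=5$ and equality holds throughout. Since $w_0$ is polystable, we may replace it by its limit. Then
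\[
\Theta=xl_0(y,z)\cdot Q_0(y,z),\qquad\Theta'=x^2\cdot x^2 .
\]
If $z^2$ divided $l_0Q_0$, the weights $(1,1,-2)$ would give $\mu(\Gamma)=\mu(\Theta)\le-2$ and $\mu(\Psi)\le0$. So $l_0Q_0$ has distinct roots. The identity component of the stabilizer of $w_0$ is therefore our one-parameter subgroup.

After a translation, $w_0$ consists of the highest or of the lowest weight parts of $w$. The first case is impossible, since $w$ lies over $W^{\sst}$. So at $w$ the form $\Theta$ has lowest part $xl_0\cdot Q_0$, and all weights of $\Psi$ are at least $6$. The Schur complement of the block $\langle xl_0,Q_0\rangle$ in $\Theta$ then has weights at least $8$. It follows that at $w$
\[
\Theta=xl\cdot Q+c\,x^2\cdot x^2,\qquad\Psi=(xl\wedge Q\wedge x^2)^2,
\]
where $lQ$ has distinct zeros on $x=0$. By Lemma \ref{lem:special}, $c=0$.

Suppose that such points $w$ lie over infinitely many points of $W\git G$. Then they dominate the locus of pairs $xl\cdot Q$ in $Z$. Specializing, we find one over the point $l_1l_2\cdot l_3l_4\in Z$, with $\Theta'=l_1^2\cdot l_1^2$.

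The quartic $l_1^4$ is nonzero at the nodes $L_2\cap L_3$ and $L_2\cap L_4$. So both smoothing parameters $x_{23}^2$ and $x_{24}^2$ generate the exceptional ideal at this point. But
\[
x_{23}^2x_{24}^2=x_{34}^2\Big(\frac{x_{23}x_{24}}{x_{34}}\Big)^2\in x_{34}^2\,I_Z^2,
\]
and $x_{34}^2$ vanishes there. This contradiction proves the claim.
\end{proof}

\section{Proofs of main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:first} and Lemmas \ref{lem:generic} and \ref{lem:second}, an invariant prime divisor of $\hW^{\sst}$ is $E$, or $E_\II$, or comes from $T$. Conversely, all of these divisors are generically stable. Indeed, at a general point $\Gamma$ is stable, and either $\sigma\ne0$ or $\Theta$ is nondegenerate.

By Propositions \ref{prop:open} and \ref{prop:valuations}, these divisors induce on $\mathbb K$ exactly the valuations of the prime divisors of $\cM$. Now apply Lemma \ref{lem:CM}, Proposition \ref{prop:classes} and \eqref{eq:L5}. For sufficiently divisible $k$ they give equalities of subspaces of $\mathbb K$:
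\[
H^0(\fMK,k\lambda)=H^0(\cM,k\lambda)=H^0(\hW^{\sst},kL_5)^G=H^0(U,kL_5).
\]
The class $\lambda$ is ample on $\fMK$, and $L_5$ is ample on $U$ by Proposition \ref{prop:ample}. Taking Proj gives the isomorphism.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:geometry}]
The variety $T^\circ$ has rational class group of rank one and no nonconstant units. Its complement in $U$ contains exactly two divisors. This gives the rank, and the relation is in Proposition \ref{prop:classes}. The closed invariant sets $E$ and $D_\IV$ are disjoint, because $\sigma\ne0$ on $Z$. So their images are disjoint. The contraction is $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:list}]
One has $\mu(\Theta)=\mu(C)$ if $\sigma=0$, and $\mu(\Theta)=\max(\mu(\Gamma),\mu(C))$ otherwise. Put $p=(1:0:0)$ and $L=\{z=0\}$, and write $C$ in terms of $\partial_x,\partial_y,\partial_z$.

The weights $(2,-1,-1)$ destabilize (2) and (3), and $(1,1,-2)$ destabilizes (4). The two cases of (5) are destabilized by $(5,-1,-4)$ and $(4,1,-5)$.

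Consider (1). If $C=\partial_x^2$, then $J=0$ means $\Gamma(p)=0$, and $(2,-1,-1)$ destabilizes. If $C=\partial_x\partial_y$, we may assume that $\Gamma$ is singular at $p$, by Lemma \ref{lem:poncelet}. As $J=0$, the monomial $x^2y^2$ is absent. The weights $(1,0,-1)$ then give $\mu(\Gamma)\le1$ and $\mu(C)=-1$.

Conversely, let $(1,r,-1-r)$ be destabilizing weights, with $-\frac12\le r\le1$. If $\mu(\Gamma)\ge0$, then $\sigma=0$, $\mu(C)<0$ and $\mu(\Gamma)+2\mu(C)<0$. This gives (1). Now assume that $\mu(\Gamma)<0$.
\begin{itemize}
\item Suppose that $\partial_z^2$ occurs in $C$. Then $\mu(\Gamma)<-\frac{29}8(1+r)$, which is less than the weight of $xz^3$. This gives (2).
\item Suppose that $\partial_z^2$ does not occur but $\partial_y\partial_z$ does. Then $\mu(\Gamma)<-\frac{29}{16}$. If (2) fails, the weight of $xz^3$ forces $r>-\frac1{16}$. Then $y^3z$ has too large a weight, so $z^2$ divides $\Gamma$. This gives (4).
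\item Suppose that neither occurs, so that the flag is as in (5). If $r>0$, then $\Gamma=z(cy^3+zQ)$, which gives (5). If $r\le0$, then $p$ has multiplicity at least three. If $\partial_y^2$ does not occur, we get (2) or (3). If it occurs, then $\mu(\Gamma)<r$, so $xy^2z$ and $xy^3$ are absent. This gives (2) or (5).
\end{itemize}

For the last assertion, a point outside $E$ is semistable exactly when some local invariant function vanishes on $Z$ but not at the point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:threefolds}]
The first assertion is Proposition \ref{prop:sing}. Regular nets form a smooth open subset of $\hW$.

\emph{Step 1: $X_q$ is K-semistable if and only if $q\in\hW^{\sst}$.} On the regular nets, the CM class of the family and its sections agree with $L_5$ and its sections, because they agree in codimension one. If $q$ is semistable, some section of a multiple of $L_5$ on $U$ is nonzero at $q$. Then $X_q$ is K-semistable by Lemma \ref{lem:CM}.

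For the converse, write $L_5$ as a positive combination of $L_\epsilon$ and an ample class $L_a$ with $a>5$. Sections of a large multiple of $L_5$ are sums of products of sections of multiples of these two classes. All of these extend over the regular nets, and the sections of multiples of $L_\epsilon$ vanish at unstable points. So $X_q$ is K-unstable for unstable $q$.

\emph{Step 2: the conditions are sufficient.} If $I_{30}\ne0$, then $\Gamma$ and $\Theta$ are both semistable. The form $\Theta$ stays nondegenerate in any semistable limit, so $q\in\hW^{\sst}$.

Assume (a)--(c). Then $q\in W^{\sst}$ by Theorem \ref{thm:list}. Suppose that its orbit closure meets $Z^{\sst}$. Then $\Lambda\ne0$, since $D_\IV\cap Z=\emptyset$. The limit in $Z^{\sst}$ is reached with $\mu(\Gamma)=\mu(\Theta)=0$. Hence a one-parameter subgroup of $\SL(N)\times\SL(V)$ degenerates $q$ to a net of type $(2,2)$.

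By (a), its two conics are distinct. So the subgroup has weights proportional to $(1,0,-1)$ on $N$ and $(\frac12,\frac12,-\frac12,-\frac12)$ on $V$. Therefore $q$ has the block form
\begin{equation}\label{eq:tangential}
\begin{pmatrix}zA_1&yB_1+zB_2\\ yB_1^t+zB_2^t&xA_2+yA_3+zA_4\end{pmatrix}.
\end{equation}
This form says exactly that $q(1,0,0)$ is tangential, contrary to (b).

\emph{Step 3: the conditions are necessary.} Let $q\in\hW^{\sst}$ be regular with $I_{30}=0$. Theorem \ref{thm:list}(1) gives (c).

Suppose that $\Gamma$ is unstable. Then $\Lambda=0$, and $\Gamma$ has a triple point $p$, or a line component $L$ that is an inflectional tangent at $p$. In both cases $q(p)$ has rank $2$. At a triple point of rank $3$ with vertex $v$, the plane $q(N)v$ would be isotropic for a nondegenerate ternary form. On $L$, the factor $g$ in $\adj q|_L=g\,vv^t$ has odd degree, and it can vanish only at $p$. So $\Theta(p,\cdot)=0$, and Theorem \ref{thm:list} shows that $q$ is unstable. Hence $\Gamma$ is semistable.

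If (a) fails, then $\Gamma$ degenerates to a smooth double conic. The limit in $T$ has $I_{30}=0$. It is fixed by $\mathrm{SO}_3$, because $T\to\bP^{14}$ is finite. So it has a conic of members of rank $2$, and it is of type $(2,2)$. This limit lies in $Z^{\sst}$, a contradiction.

If (b) fails, then $q$ has the form \eqref{eq:tangential}, where $A_1$ and $A_2$ are invertible because $\Gamma$ has no triple point. It degenerates, with $\mu(\Gamma)=0$, to the net $q_0$ with $B_2=A_3=A_4=0$. An eigenvector of $A_1^{-1}B_1A_2^{-1}B_1^t$ generates a proper invariant subspace, so $q_0$ is not simple. If $\Lambda\ne0$, the limit lies in $Z^{\sst}$. If $\Lambda=0$, then $\Theta(q_0)=0$, so $\mu(\Theta)<0$. Both are contradictions.

\emph{Step 4: the stacks.} Over $U\setminus(\Delta_\I\cup\Delta_\II)$, all points of $\hW^{\sst}$ are regular nets. So the family $X_q$ defines a morphism $\Xi\colon[\hW^{\sst}/G]\to\MK$ over this common good moduli space.

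An element of a stabilizer that acts trivially on $X_q$ preserves every linear space $L_x$ from the proof of Proposition \ref{prop:open}. It therefore fixes $\Gamma$ pointwise. As $\Gamma$ is not supported on a line, the element is trivial. So $\Xi$ is representable. It is also cohomologically affine, hence affine \cite[Section 3]{Alp13}.

By Proposition \ref{prop:open}, $\Xi$ is an isomorphism outside closed substacks of codimension at least two on both sides. Both stacks are normal, so $\Xi$ is an isomorphism. The threefolds are nodal by (b) and Proposition \ref{prop:sing}.
\end{proof}

\begin{exam}
The net
\[
q=\begin{pmatrix}0&0&z&y\\0&z&y&x\\z&y&y&0\\y&x&0&0\end{pmatrix}
\]
has the irreducible discriminant $(xz-y^2)^2-y^3z$. Its only member of rank $2$ lies at the $A_4$ point $(1:0:0)$, and it is not tangential. By Step 3 above, $\Lambda\neq0$. So $X_q$ is a one-nodal $V_{22}$ of type III. It is K-unstable, because (a) fails. Thus the generality assumption in \cite{DK25} cannot be removed, even for K-semistability.
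\end{exam}

\end{document}
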